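\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fL}{\mathfrak L}
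\newcommand{\fr}{\mathfrak r}
\newcommand{\w}{\mathsf w}
\newcommand{\kk}{\mathsf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bg}{\mathrm{bg}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Navier--Stokes chaos at every large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct one smooth, time-independent shear force on the flat two-torus for which the Navier--Stokes equations have positive topological entropy at every sufficiently small viscosity. The same construction gives a Lipschitz force for which the entropy stays bounded away from zero in the inviscid limit, and H\"older forces for which it diverges. The laminar flow contains rescaled copies of one reference profile, made of twelve neutrally stable shear layers. At each viscosity, one copy carries chaotic solutions, and a suitable streamwise period keeps the spectrum of the other copies off the imaginary axis. The proof is not computer-assisted.
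\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{The Navier--Stokes equations and the problem of chaos}

Let $\T=\R/2\pi\Z$ and $e_1=(1,0)$, and denote points of $\T^2$ by $(x,y)$. For a viscosity $\nu>0$ and a time-independent force $f\in L^2(\T^2;\R^2)$ of zero mean, we consider
\begin{equation}\label{eq:NS}
\partial_tu+(u\cdot\nabla)u+\nabla\pi=\nu\Delta u+f,\qquad \Div u=0,\qquad\int_{\T^2}u=0 .
\end{equation}
These equations have a global attractor $\mathcal A_{\nu,f}$. It is compact in $H^1$ and is the union of all trajectories that are bounded for $t\in\R$; see \cite[Chapter~III]{Temam}. Let $N(T,\delta)$ be the largest number of such trajectories of which any two are at $H^1$-distance at least $\delta$ at some time in $[0,T]$. Then
\[
\htop(\nu,f)=\lim_{\delta\downarrow0}\limsup_{T\to\infty}\frac1T\log N(T,\delta)
\]
is the topological entropy of the time-one map on $\mathcal A_{\nu,f}$. We call \eqref{eq:NS} \emph{chaotic} if this number is positive.

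Kolmogorov proposed to study turbulence through the dynamics of \eqref{eq:NS} for a fixed force as $\nu\downarrow0$, with a shear force as the model case; see \cite{Arnold,MS} and \cite[Section~I.12]{AK}. For $f=-U''(y)e_1$ the laminar flow is $\nu^{-1}Ue_1$, so its Reynolds number is proportional to $\nu^{-2}$. Since the work of Ruelle and Takens \cite{RT}, the dynamics has been expected to be chaotic once this number is large. This fails for some forces: if $U=\sin y$, the attractor is a single point for every $\nu$ \cite{Marchioro}. The most basic form of the question is therefore the following.

\begin{problem}[Chaos at all large Reynolds numbers]\label{prob}
Is there a single smooth, time-independent force $f$ such that $\htop(\nu,f)>0$ for every sufficiently small $\nu>0$?
\end{problem}

Cadiot \cite{Cadiot} has recently given a computer-assisted proof of chaos for $f=\sin(4y)e_1$ and $\nu$ close to $0.038$. To our knowledge, no fixed force was known to produce chaos even along a sequence $\nu\downarrow0$.

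\subsection{Main result}

We answer Problem~\ref{prob} affirmatively, within the class of shear forces.

\begin{theorem}[Chaos at every large Reynolds number]\label{thm:main}
There exist a smooth force $f=F(y)e_1$ of zero mean and $\nu_0>0$ such that
\[
\htop(\nu,f)>0\quad\text{for every }0<\nu\le\nu_0,\qquad\text{and}\qquad\lim_{\nu\downarrow0}\nu^{-1}\htop(\nu,f)=\infty .
\]
Moreover, let $\gamma=k+\beta$, where $k\ge0$ is an integer and $0<\beta\le1$. Then there exist a force $f=F(y)e_1$ of zero mean and class $C^{k,\beta}$, and constants $c,\nu_0>0$, such that
\begin{equation}\label{eq:rate}
\htop(\nu,f)\ge c\,\nu^{\frac{\gamma-1}{\gamma+3}}\qquad\text{for every }0<\nu\le\nu_0 .
\end{equation}
In particular, $\liminf_{\nu\downarrow0}\htop(\nu,f)>0$ for a Lipschitz force. For every $\beta<1$, there is a force in $C^{0,\beta}$ with $\htop(\nu,f)\to\infty$.
\end{theorem}

\begin{remark}
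By scaling, the first assertion says that at unit viscosity the force $Gf$ produces chaos for every large $G$. The variational principle then gives ergodic invariant measures of positive entropy. Our solutions also solve the equations on $\T^d$, $d\ge3$, and so give compact invariant sets of positive entropy there.
\end{remark}

\begin{remark}
We do not claim that the chaotic solutions are attracting. In particular, Theorem~\ref{thm:main} does not decide Kolmogorov's conjectures on minimal attractors \cite{Arnold}. Our forces are not analytic, and the theorem does not cover $f=\sin(4y)e_1$.
\end{remark}

\subsection{Construction and proof strategy}

The plan comes from Niebel's construction of a fast dynamo \cite{Niebel}. There, rescaled copies of one unstable flow occupy disjoint cells. Each copy serves one interval of diffusivities, and the intervals overlap. The selected copy is glued to the others by means of a uniform estimate for their resolvent. We use this scheme to transfer a family of chaotic solutions instead of an eigenvalue.

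\smallskip\noindent\emph{The reference model.}
At unit viscosity and wavenumber, the vortex sheet $4\sqrt3\sgn y$ has an explicit neutral mode. We smooth the sheet and place twelve copies far apart, with alternating orientation. Their amplitudes interact linearly through exponential tails, and nonlinearly through the mean flow created by their Reynolds stresses. For suitable distances and detunings, the amplitude equations reduce to a periodically forced oscillator with a horseshoe.

\smallskip\noindent\emph{The multiscale construction.}
We take $f=-U''e_1$, where $U$ contains a copy of the reference profile of width $\ell_n$ and amplitude $q^{-n}/\ell_n$ for every $n$. Here $q>1$ is close to $1$. The $n$-th copy is selected when $q^n\le\nu^{-2}<q^{n+1}$, and we then look for solutions of period $2\pi/K$ in $x$, with $K\approx1/\ell_n$. The force is smooth if $\ell_n$ decreases subexponentially.

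\smallskip\noindent\emph{The other scales.}
The other cells may be unstable. It is enough that their spectrum stays uniformly away from the imaginary axis. Much smaller cells are dominated by viscosity. Much larger cells have enormous Reynolds numbers, but see only short waves, which we control by a multiplier depending on the phase speed. There remain boundedly many cells of comparable size. We remove their neutral modes by adjusting the integer $K$ after $\nu$ is given. This step uses analytic continuation in the wavenumber and needs a compact resolvent. For that reason we add a weak linear shear around each copy.

\smallskip\noindent\emph{The nonlinear gluing.}
The oscillating part of a chaotic solution is exponentially small at the other cells. Its mean flow is not, but it varies slowly there, and we include it in the background operator. A single fixed-point argument then solves the local and the background equations together.

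\subsection{Relation to earlier work}

The closest result is \cite{Cadiot}. It gives a transverse homoclinic orbit for an explicit force, which persists under small changes of the viscosity. Computer-assisted constructions of periodic solutions appear in \cite{ArioliKoch,BBLV}. Vakulenko \cite{VakM,VakB} realises hyperbolic dynamics in convection models, with parameters chosen according to the target dynamics. Torres de Lizaur \cite{TdL} obtains chaos for the Euler equations on certain manifolds of high dimension.

For small viscosity, positive Lyapunov exponents are known for stochastically forced Galerkin truncations \cite{BPS}. Upper bounds for the entropy go back to Ruelle \cite{Ruelle}. The lower bounds for the attractor dimension in \cite{BV,Liu} count unstable modes of a steady state and do not imply positive entropy.

From \cite{Niebel} we take the cells with buffers of width $\sqrt{\ell_n}$, the splitting into a selected cell and a background, and the use of a regularised discontinuous flow as the starting point. The overlapping parameter intervals appear earlier in \cite{CSV}. The spectrum of the viscous vortex sheet is classical \cite{TG,Drazin}. Turaev and Zelik \cite{TZ} derived chaos from the weak interaction of localised structures in Ginzburg--Landau equations. Slaved variables are used to prescribe reduced dynamics in \cite{VakM,VakB}. The multiplier in Lemma~\ref{lem:short} is a frequency-dependent form of Arnold's energy--Casimir functional \cite[Section~II.4]{AK}.

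\subsection{Organisation of the paper}

Section~\ref{sec:setting} fixes the functional setting. Sections~\ref{sec:layer} and~\ref{sec:reference} construct the neutral layer and the chaotic reference profile. The force is defined in Section~\ref{sec:force}, and the background is estimated in Section~\ref{sec:background}. Section~\ref{sec:finish} proves Theorem~\ref{thm:main}. Appendix~\ref{sec:ode} treats the amplitude equations.

\section{The equations near a shear flow}\label{sec:setting}

We work at unit viscosity on $\T\times\R$ or $\T\times\T_L$, where $\T_L=\R/L\Z$ and $L\ge1$. On $\T_L$, the distance to $0$ is denoted by $|y|$. Vorticities $\omega$ and sources $F$ have zero mean in $x$. We write $\psi=\Delta^{-1}\omega$ and $\nabla^\perp\psi=(-\psi_y,\psi_x)$. We use the norm $\norm\omega_{H^1}=\norm{\nabla\omega}_2\ge\norm\omega_2$ and the dual norm on $H^{-1}$. Primes on profiles denote $\partial_y$.

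For a real profile $V(t,y)$, put
\begin{equation}\label{eq:B}
B_V\omega=V\omega_x-V''\psi_x=(\partial_x^2-\partial_y^2)(V\psi_x)+2\partial_x\partial_y(V\psi_y),
\end{equation}
\[
\cP_V=\partial_t-\Delta+B_V,\qquad\cD_V=\partial_t-\Delta+V\partial_x .
\]
Let $Q(\omega,\tilde\omega)$ be $\Div(\tilde\omega\nabla^\perp\psi)$ minus its mean in $x$, and let $s(\omega)$ be the mean in $x$ of $\psi_x\psi_y$. With the heat kernel $G$ of $\T_L$, we set
\[
(Zs)(t)=\int_0^\infty\partial_yG(\tau)*s(t-\tau)\dd\tau ,
\]
so that $(\partial_t-\partial_y^2)Zs=\partial_ys$. If $V=V(y)$ and
\begin{equation}\label{eq:N}
\cN_V(\omega):=\cP_V\omega+B_{Zs(\omega)}\omega+Q(\omega,\omega)=0\qquad\text{for }t\in\R,
\end{equation}
then $(V+Zs(\omega))e_1+\nabla^\perp\psi$ solves the Navier--Stokes equations with force $-V''e_1$. One sees this by splitting the equations into their mean in $x$ and the remainder.

A \emph{weight} is a function $\w(y)\ge1$ whose logarithm has Lipschitz constant at most $1/4$. For $\omega\in C(\R;L^2)$ and $F\in L^2_{\rm loc}(\R;H^{-1})$, we define
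\[
\norm\omega_{\cX_\w}=\sup_t\left(\norm{\w\omega(t)}_2+\norm{\w\omega}_{L^2(t,t+1;H^1)}\right),\qquad
\norm F_{\cY_\w}=\sup_t\norm{\w F}_{L^2(t,t+1;H^{-1})}.
\]
We omit the index if $\w=1$. We also put $|s|_*=\int\sup_t|s(t,y)|\dd y$.

\begin{lemma}\label{lem:basic}
The following statements hold, with constants independent of $L$ and $\w$.
\begin{enumerate}[(a)]
\item For bounded $V$, the operator $\cD_V$ has an inverse $\cY_\w\to\cX_\w$, whose norm is bounded independently of $V$.
\item We have $\norm{V\omega_x}_{\cY_\w}\le C\norm V_\infty\norm\omega_{\cX_\w}$ and $\norm{V''\psi_x}_{\cY_\w}\le C\norm{V'}_\infty\norm\omega_{\cX_\w}$. Both $Q(\omega,\tilde\omega)$ and $Q(\tilde\omega,\omega)$ are bounded in $\cY_\w$ by $C\norm\omega_{\cX_\w}\norm{\tilde\omega}_\cX$.
\item We have $\norm{\w^2s(\omega)}_\infty+\norm{\w^2\partial_ys(\omega)}_{L^\infty L^2}\le C\norm\omega_{\cX_\w}^2$.
\item Let $V$ be bounded and let $\cK(t)\colon H^1\to H^{-1}$ have norm at most $N$. Suppose that $\cD_V+\cK$ has an inverse $L^2(\R;H^{-1})\to L^2(\R;H^1)$ of norm at most $A$. Then it has an inverse $\cY\to\cX$ of norm at most $C(A)(1+N)$.
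\end{enumerate}
\end{lemma}

\begin{proof}
Testing $\cD_V\omega=F$ with $\w^2\omega$ gives $\frac{\dd}{\dd t}\norm{\w\omega}_2^2+\norm{\w\omega}_{H^1}^2\le C\norm{\w F}_{H^{-1}}^2$, which proves (a). For (b) and (c), use $\norm{\w\nabla\psi}_{H^1}\le C\norm{\w\omega}_2$, the embedding $H^1\subset L^4\cap L^\infty_yL^2_x$, and $V''\psi_x=(V'\psi_x)'-V'\psi_{xy}$.

In (d), conjugation by $\e^{-|t-t_0|/(2A)}$ changes the operator by at most $1/(2A)$. Hence it is invertible in these weighted spaces, uniformly in $t_0$. This bounds $\omega$ in $L^2(t_0,t_0+1;H^1)$. Now apply (a) with source $F-\cK\omega$.
\end{proof}

The kernel $G(\tau,\cdot)$ is even and decreases on $[0,L/2]$. Its Fourier series and its Gaussian bounds give, for $0<|y|<L/2$,
\begin{equation}\label{eq:heat}
\int_0^\infty\partial_yG\dd\tau=\frac yL-\frac{\sgn y}2,\qquad|\partial_yG|\le C|y|\tau^{-3/2},\qquad\int_0^\infty|\partial_y^2G|\dd\tau\le\frac C{|y|}.
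\end{equation}
They also give $\norm{\partial_yG(\tau)}_2\le C\tau^{-3/4}$ and $\norm{\partial_y^2G(\tau)}_\infty\le C\tau^{-3/2}$, which we use for $\tau\le1$ and $\tau\ge1$, respectively. Since the sign of $\partial_yG$ does not depend on $\tau$, we obtain
\begin{equation}\label{eq:Z}
\norm{Zs}_\infty\le\tfrac12|s|_*,\qquad\norm{\partial_yZs}_\infty\le C\left(|s|_*+\norm{\partial_ys}_{L^\infty L^2}\right).
\end{equation}

For the fixed-point arguments on $\T\times\T_L$, we give bounded subsets of $\cX_\w$ the strong topology of $L^2_{\rm loc}(\R;L^2)$. We give bounded subsets of $\cY_\w$ the weak topology of $L^2_{\rm loc}(\R;H^{-1})$. Closed balls of $\cY_\w$ are then compact and metrisable. The inverses in (a) and (d) are continuous for these topologies, by the Aubin--Lions lemma and uniqueness. The nonlinear terms in \eqref{eq:N} are continuous too, because they are bounded and, by \eqref{eq:B}, converge in distributions.

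Finally, for a wavenumber $\alpha>0$, let $D_\alpha=\partial_y^2-\alpha^2$ on $\R$. The Orr--Sommerfeld operator is
\[
\cL_\alpha\omega=D_\alpha\omega-i\alpha(V\omega-V''\psi),\qquad\psi=D_\alpha^{-1}\omega .
\]
We put $\norm\omega_+^2=\norm{\omega'}_2^2+\alpha^2\norm\omega_2^2$ and denote the dual norm by $\norm\cdot_-$. Testing with $\omega$ gives
\begin{equation}\label{eq:energy}
\norm\omega_+\le\norm{(\lambda-\cL_\alpha)\omega}_-+\norm{V''\psi}_2,\qquad\Re\lambda\ge0 .
\end{equation}

\begin{lemma}[High frequencies]\label{lem:high}
Let $V\in C^\infty(\R)$ with $V''$ compactly supported, and let $\alpha_0>0$. There is $N$ such that $\norm\omega_+\le2\norm{(\lambda-\cL_\alpha)\omega}_-$ whenever $\omega\in H^1$, $V\omega\in L^2$, $\alpha\ge\alpha_0$, $\Re\lambda\ge0$ and $\alpha+|\lambda|\ge N$.
\end{lemma}

\begin{proof}
For large $\alpha$, use \eqref{eq:energy} and $\norm\psi_2\le\alpha^{-3}\norm\omega_+$. Suppose that the claim fails along a sequence with $\alpha$ bounded, $|\lambda|\to\infty$ and $\norm\omega_+=1$. Then $\lambda\omega$ is bounded in $H^{-1}_{\rm loc}$, so $\omega\rightharpoonup0$. Hence $V''\psi\to0$ in $L^2$, contrary to \eqref{eq:energy}.
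\end{proof}

\section{A neutrally stable shear layer on $\R$}\label{sec:layer}

For an integer $j\ge1$, the eigenvalue problem for the stream function is
\begin{equation}\label{eq:OS}
D_j^2\varphi-\lambda D_j\varphi-ij(VD_j\varphi-V''\varphi)=0 .
\end{equation}
For bounded $V$, we interpret the last term through
\begin{equation}\label{eq:form}
\int\chi\,(VD_j\varphi-V''\varphi)=-\int V(\chi''\varphi+2\chi'\varphi'+j^2\chi\varphi).
\end{equation}
The left-hand side of \eqref{eq:OS} is then a bounded map $H^2\to H^{-2}$. It depends norm-continuously on $V\in L^2+L^\infty$.

Let $\Re\lambda>-1/2$. For $\chi=\bar\varphi$, the velocity term is at most $C\norm V_\infty\norm{D_j\varphi}_2\norm\varphi_+$. By the Lax--Milgram lemma, the map is therefore invertible when $j+|\lambda|$ exceeds a constant depending only on $\norm V_\infty$. If $V$ is constant on two half-lines, the map is Fredholm of index zero. Indeed, $V$ is then a compactly supported function plus a smooth profile with compactly supported derivative. The first gives a compact term, and the second a term that is skew-adjoint up to a compact one.

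\subsection{The discontinuous flow}

The eigenvalue in the next lemma goes back to \cite{TG,Drazin}. We include the computation because we also need the eigenfunctions.

\begin{lemma}\label{lem:sheet}
Let $V=\rho\sgn y$ with $\rho>0$, and let $\Re\lambda>-1/2$. Then \eqref{eq:OS} has a non-zero solution in $H^2$ if and only if $\lambda=j^2\lambda_*(\rho/j)$, where
\[
\lambda_*(\rho)=\tfrac16(a-4)(a+2),\qquad a=\bigl(1+2\sqrt3\rho\bigr)^{1/2}-1 .
\]
For $\rho=4\sqrt3$, the only imaginary eigenvalue is $\lambda=0$, with $j=1$. It is algebraically simple. The eigenfunction $\varphi$ and the solution $\chi$ of the transposed equation are given for $y>0$ by
\begin{equation}\label{eq:explicit}
\varphi=2\e^{-y}-\e^{-\zeta y},\qquad\chi=\Bigl(1-\frac i{\sqrt3}\Bigr)\e^{-y}+\frac i{\sqrt3}\e^{-\zeta y},\qquad\zeta=2+i\sqrt3,
\end{equation}
together with $\varphi(-y)=\overline{\varphi(y)}$ and $\chi(-y)=\overline{\chi(y)}$.
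\end{lemma}

\begin{proof}
By scaling we may take $j=1$. Let $\zeta_\pm=(1+\lambda\pm i\rho)^{1/2}$, with positive real parts. Put $a=\zeta_++\zeta_-$ and $d=\zeta_+-\zeta_-$, so that $ad=2i\rho$. The decaying solutions on $\pm y>0$ are the solutions of $(\partial_y\pm1)(\partial_y\pm\zeta_\pm)\varphi=0$. By \eqref{eq:form}, the quantities
\[
\varphi,\qquad\varphi',\qquad\varphi''+iV\varphi,\qquad\varphi'''-iV\varphi'
\]
must be continuous at $0$. The last two conditions become
\[
d(a-1)\varphi(0)=(a+2)\varphi'(0),\qquad\bigl(a+\tfrac12(a^2+d^2)\bigr)\varphi(0)+d\varphi'(0)=0 .
\]
The determinant is $\frac a2((a+2)^2+3d^2)$. It vanishes exactly when $a(a+2)=\pm2\sqrt3\rho$. Since $\Re a>0$, this leaves only the stated value of $a$. The identity $4(1+\lambda)=a^2+d^2$ gives $\lambda=\lambda_*(\rho)$. The kernel is one-dimensional, and $\lambda_*(\rho)$ has the sign of $\rho-4\sqrt3$.

For $\rho=4\sqrt3$ we have $\zeta_+=\zeta$ and $\varphi'(0)=i\sqrt3\varphi(0)$, which gives $\varphi$. The transposed equation requires continuity of $\chi$, $\chi'$, $\chi''$ and $\chi'''-2iV\chi'$. This holds for \eqref{eq:explicit}, since
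\[
\chi(0)=1,\qquad\chi'(0)=-i/\sqrt3,\qquad\chi''(0+)=-3,\qquad\Re\chi'''(0+)=8 .
\]
Finally, $\int\chi D_1\varphi=-20/7\ne0$, so the eigenvalue is algebraically simple.
\end{proof}

\subsection{Regularisation}

\begin{proposition}[A smooth neutral layer]\label{prop:layer}
There is an odd profile $V_s\in C^\infty(\R)$, constant for $y\ge1$, for which the only imaginary eigenvalue of \eqref{eq:OS} is $\lambda=0$, with $j=1$. This eigenvalue is algebraically simple. Its eigenfunction $\varphi$ and transposed eigenfunction $\chi$, normalised by $\int\chi D_1\varphi=1$, have the following properties.
\begin{enumerate}[(i)]
\item As $y\to\pm\infty$, we have $\chi=O(\e^{-|y|})$ and $\varphi=A_\pm\e^{-|y|}+O(\e^{-3|y|/2})$. These relations may be differentiated.
\item The number $J=2\int\Im(\varphi'\bar\varphi)$ is non-zero.
\item The numbers $g_\pm=iA_\pm\int(V_s-V_s(\pm\infty))(\chi\e^{\pm y})''$ are non-zero.
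\item The function $\kk=-(\chi''\varphi+2\chi'\varphi'+\chi\varphi)$ has integral $1$. Its real and imaginary parts are linearly independent.
\end{enumerate}
\end{proposition}

\begin{proof}
Replace $\sgn y$ by an odd smoothing at scale $h$, and let $\rho$ vary in a small interval about $4\sqrt3$. The forms converge in norm as $h\to0$. By \cite[Chapters~IV and~VI]{Kato}, for small $h$ there is exactly one eigenvalue near $0$. It is simple, it is continuous in $(h,\rho)$, and no other eigenvalue is imaginary. The symmetry $\varphi(y)\mapsto\overline{\varphi(-y)}$ shows that it is real. As $\lambda_*$ changes sign, it vanishes for some $\rho(h)\to4\sqrt3$.

Suitably normalised, the eigenfunctions converge in $H^2$ to \eqref{eq:explicit}. For $|y|\ge1$ they are combinations of two exponentials, whose exponents and coefficients converge. This proves (i). The identity $\int\kk=1$ is \eqref{eq:form} with $V=1$.

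The remaining properties are open and do not depend on the normalisation. We check them for \eqref{eq:explicit}. There,
\[
J=4\Im\Bigl(-2+\frac2{1+\bar\zeta}+\frac{2\zeta}{1+\zeta}-\frac\zeta4\Bigr)=\frac1{\sqrt3},\qquad g_\pm=\mp4i\rho\Bigl(1\mp\frac i{\sqrt3}\Bigr).
\]
Moreover, $\e^{2|y|}\kk\to-8(1\mp i/\sqrt3)$ as $y\to\pm\infty$. These two limits are linearly independent over $\R$.
\end{proof}

For $a\in\CC$ and real $\omega$, we define
\[
\Xi a=2\Re\bigl(a\e^{ix}D_1\varphi\bigr),\qquad\Pi\omega=\frac1{2\pi}\int_{\T\times\R}\omega\,\e^{-ix}\chi .
\]
Then $\Pi\Xi a=a$, $\cP_{V_s}\Xi=\Xi\partial_t$ and $\Pi\cP_{V_s}=\partial_t\Pi$.

\begin{lemma}\label{lem:layer-inverse}
There is $\kappa\in(0,1/8]$ such that $\cP_{V_s}+\Xi\Pi$ has a bounded inverse $\cY_\w\to\cX_\w$ on $\T\times\R$, for $\w=\e^{2\kappa|y|}$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $(t,x)$, with variables $(\tau,j)$. Each resulting map $H^1\to H^{-1}$ is a compact perturbation of a coercive one. It is injective for $|j|\ge2$ by Proposition~\ref{prop:layer}. For $j=1$, pairing with $\chi$ gives $(1+i\tau)\int\chi\omega=\int\chi F$, so it is injective there too. The case $j=-1$ is conjugate. This identity and Lemma~\ref{lem:high} bound the inverses for large $|j|+|\tau|$.

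Plancherel's theorem now gives an inverse $L^2H^{-1}\to L^2H^1$. Conjugation by $\w$ changes the operator by $O(\kappa)$ as a map $H^1\to H^{-1}$. We conclude with Lemma~\ref{lem:basic}(d).
\end{proof}

\section{A chaotic reference profile}\label{sec:reference}

\subsection{The amplitude equations}

We need a form of chaos that survives small errors depending on the whole trajectory and on further unknowns. Let $\fL_C$ be the set of curves $z\colon\R\to\CC^n$ whose supremum norm and Lipschitz constant are at most $C$, with the topology of locally uniform convergence. Let $\fE_\delta$ be the closed ball of radius $\delta$ in $L^\infty(\R;\CC^n)$, with the weak-$*$ topology. A \emph{parameter set} is a non-empty, compact, convex and metrisable subset of a locally convex space.

A continuous vector field $X$ on $\CC^n$ is \emph{robustly chaotic} if there are $C,\delta>0$ and sets $\fL^\sigma\subset\fL_C$, indexed by the binary sequences $\sigma=(\sigma_i)_{i\ge1}$, with the following properties.
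\begin{enumerate}[(R1)]
\item If $z\in\fL^\sigma$, $\tilde z\in\fL^{\tilde\sigma}$ and $\sigma_i\ne\tilde\sigma_i$, then $\max_{[0,Ci]}|z-\tilde z|\ge\delta$.
\item Let $\fK$ be a parameter set and let $(e,\cS)\colon\fL_C\times\fK\to\fE_\delta\times\fK$ be continuous. For every $\sigma$, there are $z\in\fL^\sigma$ and $h\in\fK$ such that
\[
\dot z=X(z)+e(z,h),\qquad h=\cS(z,h).
\]
\end{enumerate}

Put $\varsigma_k=(-1)^{k-1}$. Let $g_k=g_+$ for odd $k$ and $g_k=g_-$ for even $k$. Our layers will obey the vector field
\begin{equation}\label{eq:X}
X_k(z)=\mu_kz_k+g_{k-1}t_{k-1}z_{k-1}+g_kt_kz_{k+1}+c_k|z_k|^2z_k+\frac{iJ}2\sum_{l\ne k}\varsigma_l\sgn(k-l)|z_l|^2z_k ,
\end{equation}
where $1\le k\le12$ and $t_0=t_{12}=0$.

\begin{proposition}\label{prop:ode}
Let $J$ and $g_\pm$ be non-zero, and let $c_k\in\CC$ depend only on the parity of $k$. There are $\mu_1,\dots,\mu_{12}\in\CC$ and $t_1,\dots,t_{11}>0$ for which \eqref{eq:X} is robustly chaotic.
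\end{proposition}

The proof is in Appendix~\ref{sec:ode}. It works for all $c_k$, so we shall not have to compute these coefficients.

\subsection{Twelve interacting layers}

\begin{proposition}[Chaos in the reference model]\label{prop:reference}
There are constants $b,\eta,T,r>0$ and $L_0>2b$, with $r\le1$, and a profile $V_*\in\R+C_c^\infty((-b,b))$ with the following property. Let $L\ge L_0$, and let $V\in C^\infty(\T_L)$ satisfy $\norm{V'-V_*'}_\infty\le\eta$. Then there are a weight with $\e^{\kappa(|y|-b)}\le\w\le\e^{\kappa|y|}$, and subsets $\fB^\sigma$ of $\fB=\{\norm\omega_{\cX_\w}\le r\}$, such that the following holds.
\begin{enumerate}[(i)]
\item Every $\omega\in\fB$ satisfies $|s(\omega)|_*\le1/4$.
\item If $\omega\in\fB^\sigma$, $\tilde\omega\in\fB^{\tilde\sigma}$ and $\sigma_i\ne\tilde\sigma_i$, then $\max_{[0,Ti]}\norm{\omega-\tilde\omega}_2\ge\eta$.
\item Let $\fK$ be a parameter set and let $(F,\cS)\colon\fB\times\fK\to\{\norm F_{\cY_\w}\le\eta\}\times\fK$ be continuous. For every $\sigma$, there are $\omega\in\fB^\sigma$ and $h\in\fK$ such that
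\[
\cN_V(\omega)=F(\omega,h),\qquad h=\cS(\omega,h).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The coefficients $c_k$ found in Step~3 depend only on $V_s$ and the parity of $k$. We choose $\mu_k$ and $t_k$ for these coefficients by Proposition~\ref{prop:ode}. For small $\eps>0$, define
\[
y_1=0,\qquad\e^{-(y_{k+1}-y_k)}=\eps^2t_k .
\]
Let $V_k,\varphi_k,\chi_k,\kk_k$ be the functions $V_s,\varphi,\chi,\kk$ evaluated at $\varsigma_k(y-y_k)$, and define $\Xi_k,\Pi_k$ accordingly. Let $V^0$ equal $V_k$ on $[y_k-1,y_k+1]$ and be locally constant outside these intervals. By Proposition~\ref{prop:layer}(iv), there are translates $v_k$ of fixed real test functions with $-i\int v_k\kk_k=\mu_k$. We set
\[
V_*=V^0+\eps^2\sum_kv_k,\qquad\eta=\eps^4,\qquad L_0=\eps^{-1},\qquad\w(y)=\min_k\e^{\kappa|y-y_k|}.
\]
We may take $b=O(|\log\eps|)$. After a Galilean transformation, $V(0)=V_*(0)$, and hence $|V-V_*|\le\eta|y|$. Since $\int\w^{-2}\le12/\kappa$, Lemma~\ref{lem:basic} and \eqref{eq:Z} give
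\begin{equation}\label{eq:mean}
|s(\omega)|_*+\norm{Zs(\omega)}_{L^\infty W^{1,\infty}}\le C\norm\omega_{\cX_\w}^2 .
\end{equation}

In the rest of the proof, constants are independent of $\eps$, $L$ and $V$, and $o(1)$ refers to $\eps\to0$, uniformly in $L$ and $V$. We regard functions on $\T_L$ as periodic functions on $\R$, and $\Per$ denotes summation over all translates by $L\Z$. We write $\Xi z=\sum_k\Per\Xi_kz_k$ and $\Pi=(\Pi_k)_k$. Then $\Pi\Xi=\mathrm{Id}+o(1)$, and
\begin{equation}\label{eq:close}
\sup_{y\in\R}|V-V_k|\,\e^{-\kappa|y-y_k|}=o(1).
\end{equation}

\smallskip\noindent\emph{Step 1: a right inverse.}
Let $\cK_k\omega=\Xi_k\Pi_k\omega-V_k''\psi_x$, a function on the cylinder. Given $F\in\cY_\w$, we put
\[
\omega_0=\cD_V^{-1}F,\qquad\omega_k=(\cD_{V_k}+\cK_k)^{-1}\cK_k\omega_0,\qquad\omega=\omega_0-\sum_k\Per\omega_k .
\]
By Lemma~\ref{lem:layer-inverse}, $\omega_k$ is bounded by $C\norm F_{\cY_\w}$ in the space with weight $\e^{2\kappa|y-y_k|}$. We compute
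\[
(\cP_V+\Xi\Pi)\omega-F=-\sum_k\Per\bigl((V-V_k)\partial_x\omega_k\bigr)-\sum_{k,l}\Per\cK_l(\Per\omega_k-\delta_{kl}\omega_k)-(V-V^0)''\psi_x .
\]
Each term is $o(1)\norm F_{\cY_\w}$ in $\cY_\w$. For the first sum, this follows from \eqref{eq:close}. In the second, $\cK_l$ acts on functions that are exponentially localised about points far from $y_l$. For the last term, use $(V-V^0)'=O(\eps^2)$. A Neumann series gives a uniformly bounded right inverse $\cG\colon\cY_\w\to\cX_\w$ of $\cP_V+\Xi\Pi$. It is continuous for the topologies of Section~\ref{sec:setting}, because each term of the series is.

\smallskip\noindent\emph{Step 2: the Ansatz.}
The function $Q(\Xi_ka,\Xi_ka)$ contains only the modes $j=\pm2$, for which $0$ is not an eigenvalue. Hence there is $\Theta_ka=2\Re(a^2\e^{2ix}\theta_k(y))$ with
\[
(-\Delta+B_{V_k})\Theta_ka=-Q(\Xi_ka,\Xi_ka).
\]
This equation has constant coefficients for $|y-y_k|\ge1$, and so $\theta_k,\theta_k'=O(\e^{-|y-y_k|})$. Put $\Theta z=\sum_k\Per\Theta_kz_k$. For $z\in\fL_C$ and $\xi$ in a fixed ball of $\cX_\w$, let
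\begin{equation}\label{eq:ansatz}
\omega=\eps\,\Xi z+\eps^2\Theta z+\eps^3\xi .
\end{equation}
Here and below, $z$ and $\dot z$ are evaluated at $\eps^2t$. We define $H=H(z,\xi)$ by
\begin{equation}\label{eq:H}
\cN_V(\omega)=\eps^3\left(\Xi\dot z+\cP_V\xi-H\right).
\end{equation}
We claim that, in $\cY_\w$,
\begin{equation}\label{eq:Hexp}
H=-\eps^{-2}\sum_l\Per B_{V-V_l}\Xi_lz_l-B_{Zs(\Xi z)}\Xi z-Q(\Xi z,\Theta z)-Q(\Theta z,\Xi z)+o(1).
\end{equation}
The difference $V^0-V_l$ vanishes up to the neighbouring layers, where $\e^{-|y-y_l|}=O(\eps^2)$. Therefore $\Per B_{V-V_l}\Xi_lz_l$ and $\Per B_{V-V_l}\Theta_lz_l$ are $O(\eps^2)$ in $\cY_\w$. Products of functions belonging to different layers, or to different periods, are $O(\eps^{2-\kappa}|\log\eps|)=o(\eps)$. Moreover, $\partial_t\Theta z=O(\eps^2)$. All other omitted terms are of order at least $\eps^4$ in \eqref{eq:H}, by Lemma~\ref{lem:basic} and \eqref{eq:mean}. This proves \eqref{eq:Hexp}. It also shows that $\norm H_{\cY_\w}\le C_0+o(1)$, where $C_0$ does not depend on the ball containing $\xi$.

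\smallskip\noindent\emph{Step 3: projection onto the neutral modes.}
We show that
\begin{equation}\label{eq:projection}
\sup_t\norm{\Pi H-X(z)}_{L^2(t,t+1)}=o(1).
\end{equation}
Apply $\Pi_k$ to the first term of \eqref{eq:Hexp}. By \eqref{eq:form}, the coefficient of $z_l$ is
\[
i\eps^{-2}\int(V-V_l)(\chi_k''\varphi_l+2\chi_k'\varphi_l'+\chi_k\varphi_l)+o(1).
\]
This tends to $\mu_k$ if $l=k$, and to zero if $|l-k|\ge2$. Let $k$ be odd and $l=k\pm1$. Only the layer at $y_k$ and the adjacent gap facing away from $y_l$ contribute to the limit. There we have $V^0-V_l=V_k-V_s(\pm\infty)$ and $\varphi_l\sim A_\pm\e^{\pm(y-y_l)}$. The limit is thus $g_+t_k$ or $g_-t_{k-1}$. Reflection about the midpoint of $y_k$ and $y_l$ gives the same limit with $k$ and $l$ exchanged. We have recovered the linear part of \eqref{eq:X}.

Next, $s(\Xi z)=\sum_l|z_l|^2\Per s_l+o(1)$ in the norm $|\cdot|_*$. Here $s_l=2\Im(\varphi_l'\bar\varphi_l)$, so $\int s_l=\varsigma_lJ$. Split the time integral defining $Z$ at $\tau=1/\eps$. From \eqref{eq:heat} and $L\ge1/\eps$, we obtain for all $y\in\R\setminus L\Z$
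\[
\int_0^\infty\partial_yG(\tau,y)\,|z_l(\eps^2(t-\tau))|^2\dd\tau=-\tfrac12\sgn(y)\,|z_l(\eps^2t)|^2+O(\eps+\eps^{1/2}|y|).
\]
Consequently,
\[
-\Pi_kB_{Zs(\Xi z)}\Xi z=\frac i2\,z_k\sum_l|z_l|^2\iint\kk_k(y)\sgn(y-y')s_l(y')\dd y'\dd y+o(1).
\]
For $l\ne k$, the double integral tends to $\varsigma_lJ\sgn(k-l)$. The term $l=k$ and the two terms of \eqref{eq:Hexp} that contain $\Theta$ give $c_k|z_k|^2z_k+o(1)$, with a constant computed from the single layer $V_k$. This defines $c_k$ and proves \eqref{eq:projection}.

\smallskip\noindent\emph{Step 4: the fixed point.}
We use the parameter set $\fK\times\{\norm E_{\cY_\w}\le C_0+1\}$. Given $(z,h,E)$, define $\omega$ by \eqref{eq:ansatz} with $\xi=\cG E$. Then $\norm\omega_{\cX_\w}\le r:=C\eps$, so \eqref{eq:mean} gives (i) for small $\eps$. Put
\[
h^+=\cS(\omega,h),\qquad E^+=H(z,\xi)+\eps^{-3}F(\omega,h),\qquad a=\Pi\cG E^+ .
\]
For small $\eps$, we have $\norm{E^+}_{\cY_\w}\le C_0+1$. Apply $\Pi_k$ to the identity $(\cP_V+\Xi\Pi)\cG E^+=E^+$. Using $\Pi_k\cP_{V_k}=\partial_t\Pi_k$, \eqref{eq:close} and \eqref{eq:projection}, we find that $(\partial_t+1)a=X(z)+o(1)$ in $L^2(t,t+1)$, uniformly in $t$. Since $z$ varies slowly, it follows that
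\[
e(\eps^2t):=a(t)-X(z(\eps^2t))=o(1)\qquad\text{uniformly in }t.
\]
For small $\eps$, we may therefore apply (R2) to the continuous map $(z,h,E)\mapsto(e,h^+,E^+)$. We obtain $z\in\fL^\sigma$, $h=h^+$ and $E=E^+$, with $\dot z=\Pi\xi$. Thus $\Xi\dot z+\cP_V\xi=E$, and \eqref{eq:H} gives $\cN_V(\omega)=F(\omega,h)$.

Let $\fB^\sigma$ consist of all functions \eqref{eq:ansatz} with $z\in\fL^\sigma$ and $\xi=\cG E$, where $\norm E_{\cY_\w}\le C_0+1$. We have proved (iii). These functions satisfy $\Pi\omega=\eps(z+o(1))$. Hence (R1) gives (ii) with $T=C\eps^{-2}$, once $\eps$ is fixed sufficiently small.
\end{proof}

\section{Construction of the force on $\T^2$}\label{sec:force}

\subsection{Choice of the profiles}

We keep the objects of Proposition~\ref{prop:reference} fixed. Choose an odd function $\Phi_2\in C^\infty(\R)$ with support $[-1,1]$ such that
\[
\Phi_2(y)=y\quad\text{for }|y|\le\tfrac12,\qquad\Phi_2(y)=\e^{-1/(1-y)}\quad\text{for }y<1\text{ close to }1 .
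\]
We require that it has exactly one critical point in $(0,1)$, and that it is a polynomial of degree two near this point.

Next, we choose $S>0$ and $W\in C_c^\infty((-b,b))$ with
\[
\norm{W'-V_*'}_\infty+S\norm{\Phi_2'}_\infty\le\eta/4 .
\]
We require that $\Phi_1(y)=W(y)+Sy$ has finitely many critical points and is a polynomial of degree two near each of them. To achieve this, take a small $S$ such that $-S$ is a regular value of $V_*'$. Then replace $V_*+Sy$ by its second Taylor polynomial near each critical point, by a change that is small in $C^2$.

Finally, we fix $q\in(1,\sqrt2]$ such that
\begin{equation}\label{eq:q}
\norm{\Lambda M^{-1}W'(\cdot/M)-W'}_\infty\le\eta/4\qquad\text{for all }\Lambda,M\in[q^{-1},q].
\end{equation}

\subsection{Scales and cells}

Let $(p_m)_{m\ge1}$ be non-decreasing, with $3\le p_m\le p_1\sqrt m$. This sequence will determine the regularity of the force. We define
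\[
\ell_m=\ell_0\,q^{-(1/p_1+\dots+1/p_m)}\le\ell_0\,q^{-\sqrt m/p_1},\qquad r_m=\sqrt{\ell_m}.
\]
Choose $\ell_0<1$ so small that $\sum_{m\ge0}r_m<1/2$ and $b\ell_m\le r_m/4$ for all $m$. Place points $a_m\in\T$ so that the intervals $(a_m-5r_m,a_m+5r_m)$ are disjoint. The force is
\begin{equation}\label{eq:force}
f=-U''(y)e_1,\qquad U=\sum_{m\ge0}U_m,\qquad
U_m(y)=\frac{q^{-m}}{\ell_m}\left[W\Bigl(\frac{y-a_m}{\ell_m}\Bigr)+\frac{Sr_m}{\ell_m}\Phi_2\Bigl(\frac{y-a_m}{r_m}\Bigr)\right].
\end{equation}
For $|y-a_m|\le r_m/2$, the bracket equals $\Phi_1((y-a_m)/\ell_m)$. The function $U_m''$ is supported in the \emph{core} $|y-a_m|\le b\ell_m$ and the \emph{rim} $r_m/2\le|y-a_m|\le r_m$.

\begin{lemma}[Regularity of the force]\label{lem:regularity}
If $p_m=3+k+\beta$ for all $m$, with $0<\beta\le1$, then $f\in C^{k,\beta}$. If $p_m\to\infty$, then $f\in C^\infty$.
\end{lemma}

\begin{proof}
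The supports are disjoint, and $|\partial_y^iU_m|\le C_iq^{-m}\ell_m^{-1-i}$ for $i\ge1$. In the first case, $q^{-m}=(\ell_m/\ell_0)^{3+k+\beta}$. So the $U_m''$ are bounded in $C^{k,\beta}$ and summable in $C^k$. In the second case, $\ell_m=q^{-o(m)}$, and the series converges in every $C^i$.
\end{proof}

\subsection{The selected cell}

Put $R=\nu^{-2}$, and let $n\ge1$ satisfy $q^n\le R<q^{n+1}$. Let $K$ be an integer with $1\le K\ell_n\le q$, to be chosen below. The substitution
\begin{equation}\label{eq:scaling}
u(t,x,y)=\nu K\,\tilde u\bigl(\nu K^2t,Kx,K(y-a_n)\bigr)
\end{equation}
leads to the equations with unit viscosity on $\T\times\T_L$, where $L=2\pi K$. The force becomes $-V''e_1$, with
\[
V=\sum_{m\ge0}V_m,\qquad V_m(y)=\frac RK\,U_m\Bigl(a_n+\frac yK\Bigr).
\]
From now on $V_m$ denotes these rescaled cells, and we put $V_\bg=V-V_n$. Up to a translation, $V_m$ equals $\Lambda_m\Phi_1(\cdot/M_m)$ around its core and $\tilde\Lambda_m\Phi_2(\cdot/\tilde M_m)$ outside its core, where
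\[
M_m=K\ell_m,\qquad\Lambda_m=\frac{Rq^{-m}}{M_m},\qquad\tilde M_m=Kr_m,\qquad\tilde\Lambda_m=\frac{S\Lambda_m}{r_m}.
\]
Since $\Lambda_n,M_n\in[q^{-1},q]$, the choices above give
\begin{equation}\label{eq:selected}
\norm{V_n'-V_*'}_\infty\le\eta .
\end{equation}

We fix a number $p\ge p_n$. Constants and thresholds may now depend on $p$, but not otherwise on $(p_m)$, $\ell_0$ or $\nu$. Directly from the definitions, we have $R\le2K^p$ and $\norm V_{W^{1,\infty}}\le K^C$ for large $K$. Moreover,
\begin{align}
\norm{V_m'}_\infty&\le Cq^{-(m-n)/3}&&\text{for }m>n,\label{eq:small}\\
M_m\ge q^{(n-m)/p},\qquad\Lambda_m&\le2M_m^{p-1}&&\text{for }m<n.\label{eq:large}
\end{align}

\section{A uniform estimate for the background}\label{sec:background}

Let $V\in C^\infty(\R)$ with $V''$ compactly supported. We denote by $\fr(V)\in(0,\infty]$ the best constant in
\[
\norm\omega_+\le\fr(V)\norm{(i\tau-\cL_j)\omega}_-,\qquad\tau\in\R,\quad j=1,2,\dots,\quad\omega\in C_c^\infty(\R).
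\]
By Plancherel's theorem, every $\omega\in L^2H^1$ with compact support in $y$ satisfies
\begin{equation}\label{eq:planch}
\norm\omega_{L^2H^1}\le\fr(V)\norm{\cP_V\omega}_{L^2H^{-1}} .
\end{equation}

\subsection{The large cells}

\begin{lemma}[Short waves]\label{lem:short}
Let $\Phi\in\{\Phi_1,\Phi_2\}$ and let $P\ge1$ be an integer. There is $M_*(P)$ such that
\[
\fr\bigl(\Lambda\Phi(\cdot/M)\bigr)\le2\qquad\text{for }M\ge M_*(P)\text{ and }0<\Lambda\le M^P .
\]
\end{lemma}

\begin{proof}
For $\Lambda\le1$ this follows from \eqref{eq:energy}, so let $\Lambda\ge1$.

\smallskip\noindent\emph{Step 1: division by $\Phi-c$.}
The isolated critical points of $\Phi$ divide $\R$ into finitely many intervals $I_i$ on which $\Phi$ is monotone. On $I_i$ we write $\Phi''=\Gamma_i(\Phi)$. Since $\Phi$ is quadratic near each such critical point, $\Gamma_i$ is constant near the corresponding value. We extend $\Gamma_i$ to $\R$ by constants.

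These functions are smooth with bounded derivatives, with one exception. On the two outer intervals for $\Phi_2$, we have $\Gamma_i(v)=v(\log^4|v|+2\log^3|v|)$ on one side of $v=0$. There we cut $\Gamma_i$ off smoothly at the scale $\delta=M^{-P}$. This changes it by $O(\delta\log^4M)$, and afterwards
\[
|\Gamma_i'(v)|+(\delta+|v|)|\Gamma_i''(v)|\le C\log^4M,\qquad|\Phi_2'|\le C(\delta+|\Phi_2|)\log^2M\quad\text{on }I_i .
\]
For $c\in\R$, the difference quotient $\gamma_i(v)=(\Gamma_i(v)-\Gamma_i(c))/(v-c)$ then satisfies $|\gamma_i|+(\delta+|v|)|\gamma_i'|\le C\log^4M$. To see this, distinguish whether $|v-c|$ exceeds $(\delta+|v|)/2$ or not.

Choose $\delta_0>0$ such that, for each isolated critical point $y_*$, both adjacent functions $\Gamma_i$ equal $\Phi''(y_*)$ within distance $\delta_0$ of $\Phi(y_*)$. Let $(\phi_i)$ be a smooth partition of unity that approximates the indicator functions of the $I_i$. Its transitions are to lie in neighbourhoods of the points $y_*$ on which $|\Phi-\Phi(y_*)|\le\delta_0/4$. Then, uniformly in $c$,
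\[
\Phi''=\sum_i\phi_i\Gamma_i(c)+(\Phi-c)\sum_i\phi_i\gamma_i(\Phi)+O(\delta\log^4M).
\]
The first sum is constant near $y_*$ unless $|c-\Phi(y_*)|>\delta_0$. After rescaling, we obtain the following for $V=\Lambda\Phi(\cdot/M)$. For every $c\in\R$ there are real functions $\beta,\gamma,e$ with
\begin{equation}\label{eq:division}
V''=\beta+\gamma(V-c)+e,\qquad\norm\gamma_{W^{1,\infty}}+\norm e_\infty\le CM^{-1},\qquad\norm{\beta'}_\infty\le C\Lambda M^{-3}.
\end{equation}
Moreover, $|V-c|\ge\Lambda/C$ within distance $M/C$ of $\supp\beta'$.

\smallskip\noindent\emph{Step 2: the multiplier.}
Let $F=(i\tau-\cL_j)\omega$ and $c=-\tau/j$. Put $g=(V-c)\omega-V''\psi$, so that $ijg-D_j\omega=F$. In particular, $\norm g_-\le E:=\norm F_-+\norm\omega_+$. We test the equation with $\omega-\gamma\psi$. By \eqref{eq:division},
\[
\Im\int g\,(\bar\omega-\gamma\bar\psi)=\int(\beta+e)\Im(\omega\bar\psi),\qquad\text{and}\qquad\Im(\omega\bar\psi)=\bigl(\Im(\psi'\bar\psi)\bigr)'.
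\]
Taking the real part of the tested equation therefore gives
\begin{equation}\label{eq:multiplier}
\norm\omega_+^2\le\norm F_-\norm\omega_++CM^{-1}E^2+j\int|\beta'||\psi||\psi'| .
\end{equation}

Near $\supp\beta'$ we have $D_j\psi=(g+V''\psi)/(V-c)$, and $V''/(V-c)=O(M^{-2})$. Let $\zeta$ be a cut-off supported in this region, with $|\zeta'|\le C/M$. Testing with $\zeta^2\psi$ yields
\[
\norm{\zeta\psi}_+\le CM^{-1}\norm\psi_{L^2(\supp\zeta)}+C\Lambda^{-1}E .
\]
We iterate this with $P$ nested cut-offs, all equal to one on $\supp\beta'$. Since $M^{-P}\le\Lambda^{-1}$, the innermost one satisfies $\norm{\zeta\psi}_+\le C\Lambda^{-1}E$. The last term of \eqref{eq:multiplier} is thus at most $CM^{-3}E^2$. The claim follows for large $M$.
\end{proof}

\subsection{The cells of comparable size}

\begin{lemma}[Choice of the wavenumber]\label{lem:tuning}
For every $N$ there is $C_N$ such that, if $\ell_n^{-1}\ge C_N$, the integer $K\in[\ell_n^{-1},q\ell_n^{-1}]$ can be chosen with
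\[
\fr\bigl(\Lambda_m\Phi_1(\cdot/M_m)\bigr)\le C_N\qquad\text{for all }|m-n|\le N .
\]
\end{lemma}

\begin{proof}
We first fix $V=\Lambda\Phi_1(\cdot/M)$. As $S>0$, the operator $\cL_\alpha$ is a bounded perturbation of a complex Airy operator. It is closed on $\{\omega\in H^2:y\omega\in L^2\}$ and has compact resolvent \cite[Section~14.3]{Helffer}. It is therefore an analytic family of type (A) near each $\alpha>0$ \cite[Chapter~VII]{Kato}.

Let $\mathcal Z$ be the set of $\alpha>0$ for which $\cL_\alpha$ has eigenvalues $\lambda$ and $-\bar\lambda$, possibly equal. One of the two has non-negative real part. By Lemma~\ref{lem:high}, the set $\mathcal Z$ is bounded, and $|\lambda|$ is bounded locally uniformly in $\alpha$. Near a given $\alpha$, choose a circle in the resolvent set that is large enough to enclose all such pairs. The enclosed eigenvalues $\lambda_i$ are those of a matrix depending analytically on $\alpha$. Hence $\prod_{i,k}(\lambda_i+\bar\lambda_k)$ is real-analytic in $\alpha$, and it vanishes precisely on $\mathcal Z$. The set of accumulation points of $\mathcal Z$ in $(0,\infty)$ is thus open, closed and bounded. So it is empty.

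The mode $j$ of the profile $t^{-1}V(\cdot/t)$ corresponds to the wavenumber $\alpha=jt$ of $V$. For all but finitely many $t\in[1,q]$, no such mode has an imaginary eigenvalue. For these $t$ we claim that $\fr(t^{-1}V(\cdot/t))<\infty$. Lemma~\ref{lem:high} covers large $j+|\tau|$. For the remaining $(j,\tau)$, first solve the coercive equation obtained by dropping the term $V''\psi$. Then correct the error by the $L^2$-resolvent and use \eqref{eq:energy}.

Finiteness of $\fr$ persists, with a uniform bound, under small changes of $(\Lambda,M)$. Indeed, divide $i\tau-\cL_j$ by the slope $\Lambda S/M$ and rescale $\tau$. The unbounded term is then $ijy$. The other terms depend continuously on $(\Lambda,M)$ as maps from $\norm\cdot_+$ to $\norm\cdot_-$, uniformly in $j$.

Now write $t=K\ell_n$. The pairs $(t\Lambda_m,M_m/t)$, $|m-n|\le N$, do not depend on $K$. They lie in a compact subset of $(0,\infty)^2$ that depends only on $N$. For each tuple of at most $2N+1$ such pairs, we have found an interval of admissible $t\in(1,q)$ that also serves all nearby tuples. A finite cover gives a uniform bound for $\fr$ and a uniform lower bound for the length of the interval. For small $\ell_n$, this interval meets $\ell_n\Z$.
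\end{proof}

\subsection{The background operator}

\begin{proposition}[Background inverse]\label{prop:background}
If $\ell_n^{-1}$ is sufficiently large in terms of $p$, then $K$ can be chosen with the following property. For every real $v(t,y)$ with
\[
\norm v_\infty\le1/8,\qquad\norm{v'}_\infty\le K^{-1/3},
\]
the operator $\cP_{V_\bg+v}$ has an inverse $\cY\to\cX$ of norm at most $K^C$.
\end{proposition}

\begin{proof}
We take $N=N(p)$ large and put $V_{\rm sm}=\sum_{m>n+N}V_m$. By \eqref{eq:small}, we can make $\norm{V_{\rm sm}'}_\infty$ smaller than any given absolute constant. By \eqref{eq:large}, we can also ensure that Lemma~\ref{lem:short} applies to all cores with $m<n-N$. We then choose $K$ by Lemma~\ref{lem:tuning}. For $m\le n+N$ we have $\tilde M_m\ge\sqrt K/C$ and $\tilde\Lambda_m\le K^C$. Thus Lemma~\ref{lem:short} also applies to these rims when $K$ is large.

Enumerate the cores and rims with $m\le n+N$ and $m\ne n$ as $\Sigma_i$. They have distance at least $\sqrt K/C$ from each other and from $\supp V_{\rm sm}$. Within distance $2K^{1/4}$ of $\Sigma_i$, the profile $V_\bg$ agrees with a rescaling $V^i$ of $\Phi_1$ or $\Phi_2$, whose second derivative is supported in $\Sigma_i$. We have $\fr(V^i)\le2$, except for the cores with $|m-n|\le N$. Those have bounded diameter and satisfy $\fr(V^i)\le C_N$.

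Let $\phi_i$ be a cut-off at scale $K^{1/4}$, equal to one within distance $K^{1/4}$ of $\Sigma_i$ and supported within twice this distance. Put $\phi_\infty=1-\sum_i\phi_i$. Suppose that $\cP_{V_\bg+v}\omega=F$. In the following estimates, vorticities are measured in $L^2(\R;H^1)$ and sources in $L^2(\R;H^{-1})$.

We regard $\omega_i=\phi_i\omega$ as a function on the cylinder, with stream function $\psi_i$. Then
\[
\cP_{V^i}\omega_i+v\,\partial_x\omega_i=\phi_iF+E_i,\qquad E_i=-[\Delta,\phi_i]\omega+\phi_iv''\psi_x+(V^i)''\partial_x(\psi-\psi_i).
\]
Within distance $K^{1/4}$ of $\Sigma_i$, the function $\psi-\psi_i$ is harmonic, and it has zero mean in $x$. So the last term of $E_i$ is at most $K^C\exp(-K^{1/4}/2)\norm\omega$. There are $O(\log K)$ indices $i$, and the $\phi_i$ have disjoint supports. Hence $\sum_i\norm{E_i}^2=o(1)\norm\omega^2$ as $K\to\infty$.

If $\fr(V^i)\le2$, we apply \eqref{eq:planch} and absorb $v\partial_x\omega_i$, using $|v|\le1/8$. For each of the remaining cores, pick $y_i\in\Sigma_i$ and translate $x$ by $\int_0^tv(t',y_i)\dd t'$. This preserves all norms and replaces $v$ by $v-v(t,y_i)$. The latter is $O(K^{-1/12})$ on $\supp\phi_i$, so the term is again absorbed. Summing over $i$, we obtain
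\[
\sum_i\norm{\omega_i}^2\le C\norm F^2+o(1)\norm\omega^2 .
\]
Next, we test the original equation with $\phi_\infty^2\omega$. The transport term drops out, and $\phi_\infty V_\bg''=V_{\rm sm}''$. With an absolute constant $C'$, this gives
\[
\norm{\phi_\infty\omega}^2\le C'\norm F\norm\omega+\bigl(C'\norm{V_{\rm sm}'}_\infty+o(1)\bigr)\norm\omega^2 .
\]
We may assume that $C'\norm{V_{\rm sm}'}_\infty\le1/4$. Since $\norm\omega^2\le2\sum_i\norm{\omega_i}^2+2\norm{\phi_\infty\omega}^2$, we conclude that $\norm\omega\le C\norm F$, uniformly in $K$ and $v$.

For $v=0$, the same proof applies with $\partial_t$ replaced by $i\tau$. The resulting maps $H^1\to H^{-1}$ on the torus are Fredholm of index zero, so they are uniformly invertible. Thus $\cP_{V_\bg}$ has an inverse $L^2H^{-1}\to L^2H^1$. The method of continuity extends this to $\cP_{V_\bg+v}$. Lemma~\ref{lem:basic}(d) and $\norm{V_\bg'}_\infty\le K^C$ complete the proof.
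\end{proof}

\section{Gluing and proof of the main theorem}\label{sec:finish}

\begin{proposition}[Entropy at a given viscosity]\label{prop:entropy}
For every $p\ge3$ there is $K_*(p)$ with the following property. Let $f$ be any of the forces in Lemma~\ref{lem:regularity}. If $p_n\le p$, $\ell_n^{-1}\ge K_*(p)$ and $q^n\le\nu^{-2}<q^{n+1}$, then
\[
\htop(\nu,f)\ge\frac{\log2}T\,\frac\nu{\ell_n^2}.
\]
\end{proposition}

\begin{proof}
We choose $K$ by Proposition~\ref{prop:background}. By \eqref{eq:selected}, Proposition~\ref{prop:reference} applies to $V_n$. Put $\varrho=Kr_n\ge\sqrt K$. Then $V_n$ is supported in $|y|\le\varrho$, while $V_\bg$ vanishes for $|y|\le5\varrho$. We take the parameter set
\[
\fK=\{h:\norm h_\cY\le\e^{-3\kappa\varrho}\}.
\]
Let $\vartheta\in C_c^\infty((-1,1);[0,1])$ equal one on $[-1/2,1/2]$. For $\omega\in\fB$, we define
\[
u_1=Z\bigl(\vartheta(4y/\varrho)s(\omega)\bigr),\qquad v=\bigl(1-\vartheta(y/\varrho)\bigr)u_1 .
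\]
Proposition~\ref{prop:reference}(i) and \eqref{eq:Z} give $|v|\le1/8$. The source of $u_1$ has distance at least $\varrho/4$ from $\supp v$, so \eqref{eq:heat} gives $|v'|\le C/\varrho\le K^{-1/3}$. For $h\in\fK$ we may therefore set
\[
\omega_\bg=\cP_{V_\bg+v}^{-1}h,\qquad u_2=Zs(\omega+\omega_\bg).
\]
We have $\norm{\omega_\bg}_\cX\le K^C\e^{-3\kappa\varrho}$. Expanding \eqref{eq:N}, we find
\begin{equation}\label{eq:split}
\cN_V(\omega+\omega_\bg)=\bigl(\cN_{V_n}(\omega)-F\bigr)+(h-\cS),
\end{equation}
where
\begin{align*}
F&=-B_{V_n+u_1-v}\,\omega_\bg-B_{u_2-Zs(\omega)}\,\omega-Q(\omega,\omega_\bg)-Q(\omega_\bg,\omega),\\
\cS&=-B_{V_\bg}\omega-B_{u_2-u_1}\,\omega_\bg-Q(\omega_\bg,\omega_\bg).
\end{align*}

We estimate these terms. Lemma~\ref{lem:basic}(c), polarised and with weight one, and \eqref{eq:Z} bound $u_2-Zs(\omega)$ by $K^C\e^{-3\kappa\varrho}$ in $L^\infty W^{1,\infty}$. The source of $Zs(\omega)-u_1$ lies in $|y|\ge\varrho/8$. The weighted form of the same estimates therefore bounds $u_2-u_1$ by $K^C\e^{-\kappa\varrho/4}$. The first term of $F$ is supported where $\w\le\e^{\kappa\varrho}$, and each of the others contains a factor $\omega\in\cX_\w$. The first term of $\cS$ is supported in $|y|\ge5\varrho$. Hence
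\[
\norm F_{\cY_\w}\le K^C\e^{-2\kappa\varrho},\qquad\norm\cS_\cY\le K^C\e^{-13\kappa\varrho/4}.
\]
For large $K$, we get $\norm F_{\cY_\w}\le\eta$ and $\cS\in\fK$.

The function $v$ depends continuously on $\omega$ in $L^2_{\rm loc}$. By the Aubin--Lions lemma, \eqref{eq:B} and uniqueness, $\omega_\bg$ depends continuously on $(\omega,h)$. Thus $(F,\cS)$ is continuous. For every $\sigma$, Proposition~\ref{prop:reference}(iii) provides $\omega\in\fB^\sigma$ and $h\in\fK$ for which both brackets in \eqref{eq:split} vanish.

We now undo the scaling \eqref{eq:scaling}. We remove the mean velocity by a Galilean transformation in $x$. This transformation does not depend on $\sigma$ and leaves $f$ unchanged. The result is a solution of \eqref{eq:NS} that is bounded in $H^1$ for $t\in\R$, and hence lies on $\mathcal A_{\nu,f}$.

For large $K$ we have $\norm{\omega_\bg}_\cX\le\eta/4$. By Proposition~\ref{prop:reference}(ii), the $2^i$ choices of $(\sigma_1,\dots,\sigma_i)$ give trajectories that separate pairwise before time $Ti/(\nu K^2)$. They separate by a distance that does not depend on $i$. Therefore $\htop(\nu,f)\ge\nu K^2T^{-1}\log2$, and $K\ge\ell_n^{-1}$.
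\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every small $\nu$ determines an index $n$ with $q^n\le\nu^{-2}<q^{n+1}$, and $n\to\infty$ as $\nu\downarrow0$.

For \eqref{eq:rate}, take $p_m=p=3+\gamma$. Then $f\in C^{k,\beta}$ by Lemma~\ref{lem:regularity}. Since $\ell_n^{-2}\ge q^{2n/p}\ge(q\nu^2)^{-2/p}$, Proposition~\ref{prop:entropy} gives $\htop(\nu,f)\ge c\nu^{1-4/p}$ for all small $\nu$. This is \eqref{eq:rate}.

For the smooth force, recall that $K_*(p)$ does not depend on the sequence $(p_m)$. We choose integers $p_m\uparrow\infty$ with $p_1=3$ and $p_m\le3\sqrt m$. We let them increase so slowly that $K_*(p_m)\le q^{\sqrt m/3}$ for all large $m$. Then $f$ is smooth, and $\ell_n^{-1}\ge K_*(p_n)$ for all large $n$. Proposition~\ref{prop:entropy} gives
\[
\nu^{-1}\htop(\nu,f)\ge T^{-1}\ell_n^{-2}\log2
\]
for every sufficiently small $\nu$. The right-hand side tends to infinity.
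\end{proof}

\appendix

\section{Robust chaos of the amplitude equations}\label{sec:ode}

Robust chaos is invariant under linear changes of coordinates. It also persists under perturbations of $X$ that are uniformly small on a large ball, since they can be included in $e$. We need one more stability property.

\begin{lemma}[Slaved variables]\label{lem:slave}
Let $Y$ be robustly chaotic. Consider the systems
\[
\dot\zeta=Y(\zeta)+o(1),\qquad\dot\xi=A_N\xi+o(\lambda_N),
\]
where the errors are continuous in $(\zeta,\xi)$ and uniform on bounded sets as $N\to\infty$. Suppose that $A_N$ is diagonal and that the real parts of its entries have modulus at least $\lambda_N\to\infty$. Then the system is robustly chaotic for large $N$.
\end{lemma}

\begin{proof}
Add to the parameter set the curves $\xi$ with $|\xi|\le1$ and a large Lipschitz bound, depending on $N$. Map $\xi$ to the unique bounded solution $\xi^+$ of $\dot\xi^+-A_N\xi^+=o(\lambda_N)+e$, with the right-hand side evaluated at the given data. For large $N$, this map is continuous and preserves the set. Now apply (R2) for $Y$, with the error $o(1)$ included in $e$. Property (R1) is inherited from $\zeta$.
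\end{proof}

\begin{lemma}[A forced oscillator]\label{lem:kerr}
There are non-zero real numbers $\beta_1,\beta_3,\varpi$ for which the following system is robustly chaotic:
\begin{equation}\label{eq:kerr}
\begin{gathered}
\dot z_1=(1-|z_1|^2)z_1,\qquad\dot z_3=(1+i\varpi-|z_3|^2)z_3,\\
\dot z_2=i(1-|z_2|^2)z_2+i\beta_1z_1+\beta_3z_3 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We first consider the planar equation
\[
\frac{\dd w}{\dd s}=\mathsf f(w,s):=i(1-|w|^2)w+i\beta_1+\beta_3\e^{i\varpi s}.
\]
For $\beta_3=0$ it is Hamiltonian, with energy $\frac14(|w|^2-1)^2-\beta_1\Re w$. For small $\beta_1>0$ there is a saddle near $-1$. Its level set is compact and contains no other critical point, so there is a homoclinic solution $w_0$. The Melnikov function is
\[
s_0\longmapsto\Re\Bigl(\e^{i\varpi s_0}\int_\R\overline{iw_0'(s)}\,\e^{i\varpi s}\dd s\Bigr).
\]
As $w_0'$ is integrable and not zero, the integral is non-zero for some $\varpi\ne0$. The Melnikov function then has simple zeros. For small $\beta_3\ne0$, the period map therefore has a transverse homoclinic point \cite[Theorem~4.5.3]{GH}. Hence an iterate has a hyperbolic invariant set on which it is conjugate to the full shift on two symbols \cite[Theorem~6.5.5]{KH}.

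We obtain $T_0,\delta_0>0$ and uniformly bounded solutions $w_\sigma$ on $\R$ such that $|w_\sigma(kT_0)-w_{\tilde\sigma}(kT_0)|\ge\delta_0$ if $\sigma_k\ne\tilde\sigma_k$. Hyperbolicity means that their variational equations have exponential dichotomies with uniform constants; compare \cite{Palmer}. By the contraction principle, if a forcing of small size $2\delta_2$ in $L^\infty$ is added, there is a unique solution within $C\delta_2$ of $w_\sigma$.

Now write $z_1=r_1\e^{i\theta}$, $z_2=w\e^{i\theta}$ and $z_3=r_3\e^{i(\theta+\varpi s)}$. With an error $e$, system \eqref{eq:kerr} becomes
\begin{equation}\label{eq:polar}
\dot r_k=(1-r_k^2)r_k+\tilde e_k\ \ (k=1,3),\qquad\dot\theta=\tilde e_\theta,\qquad\dot s=1+\tilde e_s,\qquad\dot w=\dot s\,\mathsf f(w,s)+\tilde e_w .
\end{equation}
Here $\tilde e$ is affine in $e$, with coefficients that are continuous in the coordinates. We have $\tilde e_w=O(|e|+|r_1-1|+|r_3-1|)$, and the other components are $O(|e|)$.

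Let $\delta\ll\delta_1\ll\delta_2\ll\delta_0$. To verify (R2), we regard $\tilde e$ as an unknown. Its component $\tilde e_w$ ranges over the ball of radius $\delta_2$ in $L^\infty$, and the others over balls of radius $\delta_1$. Given $\tilde e$, we solve \eqref{eq:polar} as follows. We take the unique solutions $r_k=1+O(\delta_1)$ on $\R$, and we impose $\theta(0)=s(0)=0$. Using $s$ as time, we take the unique $w$ with $|w-w_\sigma(s)|\le C\delta_2$.

By uniqueness and the Arzel\`a--Ascoli theorem, the resulting curve $z\in\fL_C$ depends continuously on $\tilde e$ in the weak-$*$ topology. From $z$ and $h\in\fK$ we compute $e(z,h)$, the corresponding new $\tilde e$, and $\cS(z,h)$. This is a continuous self-map of a compact convex set. A fixed point, given by the Schauder--Tychonoff theorem, proves (R2). Here $\fL^\sigma$ is the set of all curves $z$ produced from $w_\sigma$ in this way.

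For (R1), suppose that two such curves are $\delta$-close on $[0,2kT_0]$. The difference of their variables $s$ is continuous, vanishes at $0$, and is $O(\delta)$ modulo $2\pi/\varpi$. So it is $O(\delta)$. Comparing the variables $w$ at the time when $s=kT_0$ gives $|w_\sigma(kT_0)-w_{\tilde\sigma}(kT_0)|\le C\delta_2<\delta_0$. Thus $\sigma_k=\tilde\sigma_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ode}]
Let $c$ be the value of $c_k$ for odd $k$. We pass from \eqref{eq:kerr} to systems with three, six and twelve components. In each step, $N$ is a new large parameter, and terms with indices out of range are omitted.

\smallskip\noindent\emph{Three components.}
For $\varkappa\ne\pm i$, put
\[
\Gamma(\varkappa)=\frac{c-\frac{iJ}2|\varkappa|^2+\varkappa^2\bigl(c|\varkappa|^2+\frac{iJ}2\bigr)}{1+\varkappa^2}.
\]
As $\varkappa\to i$, the numerator tends to $-iJ\ne0$, whatever the value of $c$. For $k=1,2,3$, consider
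\begin{equation}\label{eq:three}
\dot\zeta_k=m_k\zeta_k+\frac{b_{k-1}\zeta_{k-1}+b_k\zeta_{k+1}}{1+\varkappa_k^2}+\Gamma(\varkappa_k)|\zeta_k|^2\zeta_k+\frac{iJ}2\sum_{l\ne k}\sgn(k-l)(1+|\varkappa_l|^2)|\zeta_l|^2\zeta_k .
\end{equation}
Choose $\varkappa_k$ near $i$ with $1+\varkappa_1^2=1+\varkappa_3^2=iJ/N$ and $1+\varkappa_2^2=J/N^2$. Then $\Gamma(\varkappa_1)=\Gamma(\varkappa_3)\sim-N$ and $\Gamma(\varkappa_2)\sim-iN^2$. Take
\[
(m_1,m_2,m_3)=(1,i,1+i\varpi),\qquad(b_1,b_2)=JN^{-5/2}(i\beta_1,\beta_3).
\]
In the variables $(N^{1/2}\zeta_1,N\zeta_2,N^{1/2}\zeta_3)$, system \eqref{eq:three} converges locally uniformly to \eqref{eq:kerr}. We fix parameters for which it is robustly chaotic.

\smallskip\noindent\emph{Six components.}
Let $A$ be a complex symmetric tridiagonal $6\times6$ matrix, and consider
\begin{equation}\label{eq:six}
\dot w_k=(Aw)_k+c|w_k|^2w_k+\frac{iJ}2\sum_{l\ne k}\sgn(k-l)|w_l|^2w_k .
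\end{equation}
We take $A_{2k,2k+1}=b_k/\varkappa_k$. As the $k$-th diagonal $2\times2$ block, we take
\[
m_k\,\mathrm{Id}-\frac N{1+\varkappa_k^2}\begin{pmatrix}\varkappa_k^2&-\varkappa_k\\-\varkappa_k&1\end{pmatrix}.
\]
Write $(w_{2k-1},w_{2k})=\zeta_k(1,\varkappa_k)+N^{-1/2}\xi_k(-\varkappa_k,1)$, so that $\zeta_k=(w_{2k-1}+\varkappa_kw_{2k})/(1+\varkappa_k^2)$. Substitution gives \eqref{eq:three} up to $O(N^{-1/2})$, and $\dot\xi_k=-N\xi_k+O(N^{1/2})$. By Lemma~\ref{lem:slave}, system \eqref{eq:six} is robustly chaotic for large $N$. After a small perturbation, the entries $\alpha_k=A_{k,k+1}$ are non-zero and satisfy $\Re(g_+g_-/\alpha_k)\ne0$.

\smallskip\noindent\emph{Twelve components.}
In \eqref{eq:X}, put $z_{2k-1}=w_k$ for $1\le k\le6$. For $1\le k\le5$, put
\[
t_{2k-1}=t_{2k}=N,\qquad\mu_{2k}=-\frac{N^2g_+g_-}{\alpha_k},\qquad z_{2k}=\frac{\alpha_k}N\Bigl(\frac{w_k}{g_-}+\frac{w_{k+1}}{g_+}\Bigr)+\frac{\xi_k}{N^2}.
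\]
For the last layer, take $t_{11}=1$, $\mu_{12}=-N^2$ and $z_{12}=\xi_6/N$. Finally, with $\alpha_0=\alpha_6=0$, let
\[
\mu_{2k-1}=A_{kk}-\alpha_kg_+/g_--\alpha_{k-1}g_-/g_+ .
\]
The equations for $w$ are then \eqref{eq:six} up to $O(1/N)$. In the equation for $z_{2k}$, $k\le5$, the terms of order $N$ cancel. Hence $\dot\xi_k=\mu_{2k}\xi_k+O(N)$ for all $1\le k\le6$. Since $|\Re\mu_{2k}|\ge N^2/C$, Lemma~\ref{lem:slave} shows that \eqref{eq:X} is robustly chaotic for large $N$.
\end{proof}

\end{document}
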